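\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\algo}[2]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}{\bf Algorithm #1:}\it\begin{itemize}#2\end{itemize}\end{minipage}}\par\medskip}

\begin{document}
\title{Learning Sums of Functions of Few Arbitrary\\ Linear Parameters on Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be any square integrable function on a convex body in $\R^d$, accessible through possibly noisy point queries. We seek an explicit approximation of $f$ that is as good in the mean square, up to $\eps$, as the best sum $\sum_{j=1}^m g_j(A_jx)$. The $k\times d$ matrices $A_j$ are arbitrary, and the terms are $\Lambda$-Lipschitz and of norm at most $\Lambda$. We compute such an approximation, in the form of a network with one hidden layer, with
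$$d^{C}\exp\big((k\log(4m\Lambda/\eps))^{C}\big)$$
queries and operations. No sparsity, separation or non-degeneracy is assumed, and the result holds for every log-concave measure. Earlier bounds were exponential in $1/\eps$ even for one term and the Gaussian measure. The method consists of

1. a search for the large Fourier coefficients of a function with respect to a log-concave measure (Algorithm 1);

2. a reduction of this search to a subspace whose dimension does not depend on $d$ (Algorithm 2).

The analysis combines optimal transport, zeros of entire functions and singular value decompositions of cumulant tensors.
\end{abstract}

\noindent{\bf AMS subject classification (MSC 2020):} 65D15, 68Q32, 41A63, 52A23

\section{Introduction}
\subsection{Learning ridge functions and their sums from point queries}
Fornasier, Schnass and Vyb\'iral \cite{FSV}, following the treatment of $k=1$ in \cite{CDDKP}, asked when a function $f(x)=g(Ax)$ with an unknown profile $g$ and an unknown $k\times d$ matrix $A$ can be learned at a cost polynomial in $d$. They gave a uniform approximation on the Euclidean ball when the rows of $A$ are compressible and the gradient matrix $H^f=\int\nabla f\,\nabla f^T$ has $k$ well conditioned directions. Their last section raises the questions of noisy values and of general convex bodies. Their model is also the building block of the sums
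\begin{equation}\label{model}
\sum_{j=1}^m g_j(A_jx),\qquad A_j\in\R^{k\times d},
\end{equation}
which include partially separable functions, projection pursuit models and all neural networks with one hidden layer.

We treat these questions together. Given a probability measure $\mu$ on $\R^d$ and $\Lambda\ge1$, let $\mathcal R(k,m,\Lambda)$ be the class of sums \eqref{model} in which each term $x\mapsto g_j(A_jx)$ is $\Lambda$-Lipschitz and has norm at most $\Lambda$ in $L_2(\mu)$. The function that we query need not belong to this class, or even be close to it. We must compete with its best approximation from the class. This is known as \emph{agnostic} learning.

\subsection{Intractability results}
Two features of our setting cannot be avoided. First, the error has to be measured on average. A ridge function can hide in a cap of exponentially small volume, and uniform approximation suffers from the curse of dimensionality already for $k=m=1$, see \cite[Remark 1]{FSV} and \cite{MUV,DM}. Second, we must be allowed to choose the points. From independent Gaussian samples, competing with a single rectified linear unit requires time $d^{\mathrm{poly}(1/\eps)}$ under standard cryptographic assumptions \cite{DKR}.

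\subsection{Recovery under structural conditions}
Compressibility was removed from the result of \cite{FSV} in \cite{TC}, while the condition on $H^f$ was kept. Sums with $k=1$ are identified in \cite{FVD} when the directions are linearly independent and a non-degeneracy condition holds. Sums of rectified linear units are learned from exact queries in \cite{CKM}. Liu \cite{Liu} recovers sums with $k=1$ and general Lipschitz profiles, provided that the directions are separated, the errors are uniformly small, and $f$ can be queried far outside the region of interest. These algorithms run in polynomial time, and all of them need $f$ to follow the model closely.

\subsection{Learning with arbitrary errors}
For the Gaussian measure, Diakonikolas, Kane, Kontonis, Tzamos and Zarifis \cite{DKKTZ} learn $g(Ax)$ agnostically from queries in time $\mathrm{poly}(d)\,O(k)^{\mathrm{poly}(\Lambda/\eps)}$. They give evidence that the exponential dependence on $1/\eps$ is necessary if the output must lie in the model class, and leave the case of other outputs open. Less is known for general log-concave measures. For classifiers that depend on $k$ halfspaces, Diakonikolas, Kane and Ma \cite{DKM} come within a constant factor of the optimal error, using only random samples. For the optimal error plus $\eps$, the best bound they record is that of polynomial regression \cite{KKMS}, namely $d^{2^{\mathrm{poly}(k/\eps)}}$.

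Our main result is the following. The model of computation is described in Section \ref{sec:model}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\mu$ be a log-concave probability measure on $\R^d$, $d\ge2$, with covariance matrix at most $I_d$. Let $\|f\|_{L_2(\mu)}\le1$ and $0<\eps<1$. At cost
\begin{equation}\label{cost}
d^C\exp\big((k\log(4m\Lambda/\eps))^C\big),
\end{equation}
and querying $f$ only in the support of $\mu$, one can compute a function $\hat f(x)=\sum_{j}a_j\cos(\omega_j\cdot x+b_j)$ such that, with probability at least $0.9$,
$$\|f-\hat f\|_{L_2(\mu)}\le\inf_{g\in\mathcal R(k,m,\Lambda)}\|f-g\|_{L_2(\mu)}+\eps .$$
\end{theorem}

The theorem covers the Gaussian measure, the cube $[-1,1]^d$ and every convex body in the unit ball. Any other convex body is reached by a dilation, which only rescales $\Lambda$. The factor $d^C$ relies on the recent proofs of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL,BK}. With the earlier bound of Klartag \cite{Kl} in their place, \eqref{cost} holds with an extra factor $d$ inside the logarithm. The constant $C$ is large, and we make no claim of practical efficiency.

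The overall plan goes back to Goldreich and Levin \cite{GL}, see also \cite{KM,GKK}: find a large Fourier coefficient of the residual, subtract, and repeat. Their search fixes one coordinate of the frequency at a time and depends on the independence of the coordinates of $x$. We instead improve a guess for the whole frequency, by looking at $f$ through Gaussian windows of various widths.

Section \ref{sec:model} reduces the problem to finding one frequency. Section \ref{sec:win} shows that the error of a guess is visible in a random window. Section \ref{sec:mod} turns this into an algorithm that is quasi-polynomial in $d$, and Section \ref{sec:gen} makes the dependence on $d$ polynomial. Section \ref{sec:ext} contains extensions.

\subsection{Notations}
The letters $C,c$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|X\|_p=(\E|X|^p)^{1/p}$, and $e_\omega(x)=e^{\ii\omega\cdot x}$. Covariances are bilinear, also for complex variables. For a tensor $T$ of order $t$, $\|T\|_F$ is the Euclidean norm of its entries and $T[v]=\langle T,v^{\otimes t}\rangle$. The Wasserstein distances are $\mathcal W_1,\mathcal W_2$, and $\mu_{\mathcal A}$ is $\mu$ conditioned on the set $\mathcal A$. Log-concave measures are assumed to have a density.

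\section{The General Model and Its Simplifications}\label{sec:model}
A query at $x$ returns a real number $Y$, drawn independently from a law that depends only on $x$. Exact evaluation is the case $Y=f(x)$. Unless stated otherwise, expectations are taken with $x\sim\mu$, and we assume $\E Y^2\le1$.

The measure is given by a sampler which, for a linear map $T$ and a vector $y$, returns a point with law proportional to $e^{-|Tx-y|^2}d\mu(x)$. The \emph{cost} counts queries, calls to the sampler and operations on real numbers. Singular value decompositions are available at polynomial cost. For a well rounded convex body given by a membership oracle, the sampler can be simulated within total variation $\delta$ in time polynomial in $d,\|T\|,|y|,1/\delta$ \cite{LV06,LV07}. Doing so changes only the constant in \eqref{cost}.

Let $\psi\ge1$ be such that every log-concave $\mu$ in dimension at most $d$, with covariance at most the identity, satisfies the Poincar\'e inequality
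\begin{equation}\label{kls}
\Var_\mu\phi\le\psi^2\,\E|\nabla\phi|^2 .
\end{equation}
One may take $\psi=C\sqrt{\log d}$ by \cite{Kl}, and $\psi=C$ by \cite{BKL,BK}. We keep $\psi$ explicit.

In the spirit of Barron \cite{Ba}, let $\mathcal B(B,L)$ be the class of real functions $\int e_\omega\,d\mathfrak m(\omega)$, where $\mathfrak m$ is a complex measure on $\{|\omega|\le L\}$ of total variation at most $B$. We shall prove the following more general statement.

\begin{theorem}\label{thm:barron}
Let $\mu$ be as in Theorem \ref{thm:main}, $p\in\{1,2\}$, $B,L\ge1$, $0<\eps<1$, and $N=\exp((\psi+\log(4BL/\eps))^C)$. At cost $d^CN$ one can compute a sum $\hat f$ of at most $N$ cosines such that, with probability at least $0.9$,
$$\E|Y-\hat f(x)|^p\le\inf_{g\in\mathcal B(B,L)}\E|Y-g(x)|^p+\eps .$$
\end{theorem}

Moving the origin multiplies each $e_\omega$ by a constant of modulus one, and this affects none of our estimates. In the analysis we therefore assume that $\E x=0$.

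\begin{lemma}\label{lem:ridge}
Every $g\in\mathcal R(k,m,\Lambda)$ is within $\eps$ in $L_2(\mu)$ of $\mathcal B(B,L)$, where $B=L=(4km\Lambda/\eps)^{Ck}$.
\end{lemma}
\begin{proof}
Write one term as $G(w)$ with $w=Ax$, where the rows of $A$ are orthonormal and $G$ is $\Lambda$-Lipschitz. By \eqref{tails} below, $\||w|\|_4\le C\sqrt k$. Hence $|G(0)|$ and $\|G(w)\|_4$ are at most $C\Lambda\sqrt k$. Let $a=Ckm\Lambda/\eps$ with $C$ large, and let $G_1(w)=G(w)\min\{1,(2-|w|/a)_+\}$. Then
$$\|G-G_1\|_2\le\|G\|_4\,\PP(|w|>a)^{1/4}\le\eps/(2m),$$
and $G_1$ is $C\Lambda$-Lipschitz. Convolve $G_1$ with the probability density proportional to $\prod_i(\sin(aw_i/4)/w_i)^4$. This changes $G_1$ uniformly by at most $C\Lambda\sqrt k/a\le\eps/(2m)$. The Fourier transform of the result is supported in $[-a,a]^k$ and bounded by $\int|G_1|\le(Ca)^{k+2}$. Fourier inversion and summation over the $m$ terms finish the proof.
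\end{proof}

Theorem \ref{thm:main} follows from the lemma, with accuracy $\eps/2$, and Theorem \ref{thm:barron}, with $p=2$ and accuracy $\eps^2/4$.

With $d^C$ samples we can estimate the covariance matrix up to a factor close to one, with probability $0.99$. After a linear change of variables, which multiplies $L$ by at most $\sqrt2$, we may thus assume from now on that
\begin{equation}\label{round}
\tfrac12I_d\preceq\Cov(\mu)\preceq I_d .
\end{equation}
The last simplification is that it suffices to find one frequency. Put
$$\widehat Y(\omega)=\E[Ye_{-\omega}(x)],\qquad \ell=\psi+\log(4L/\eps),$$
and call $\omega$ \emph{$\eps$-heavy} if $|\omega|\le L$ and $|\widehat Y(\omega)|\ge\eps$.

\begin{theorem}\label{thm:one}
At cost $d^Ce^{\ell^C}$ one can compute a list of frequencies with the following property. If an $\eps$-heavy frequency exists, then with probability at least $1/4$ the list contains an $\omega'$ with $|\widehat Y(\omega')|\ge e^{-\ell^C}$.
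\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:barron} from Theorem \ref{thm:one}]
We use the relaxed greedy algorithm \cite{Jo,Ba}. Let $\eta=\eps/16$ and $\mathcal L(h)=\E\varphi(Y-h(x))$, where $\varphi(t)=t^2/4$ for $p=2$ and $\varphi(t)=\sqrt{t^2+\eta^2}$ for $p=1$. In both cases $0\le\varphi''\le1/\eta$. Let $\kappa$ be the lower bound in Theorem \ref{thm:one} for the threshold $\eta/B$. Put $B'=B/\kappa$ and $s=\eta^2/(2B'^2)$.

Start from $h=0$. Suppose that the current $h$ satisfies $|h|\le B'$ and $\mathcal L(h)\le\mathcal L(0)+3\eta$. The residual $r=\varphi'(Y-h(x))$ can be queried, and $\E r^2\le1$. Apply Theorem \ref{thm:one} to $r$, and estimate $\widehat r$ on the list within $\eta/(2B')$ from fresh samples. Let $\omega'$ have the estimate of largest modulus, let $b$ be the argument of that estimate, and put $\chi(x)=B'\cos(\omega'\cdot x+b)$.

If $r$ has an $\eta/B$-heavy frequency, then $\E r\chi\ge B-\eta$, while $\E rg\le B$ for all $g\in\mathcal B(B,L)$. Otherwise $\E r\chi\ge-\eta$ and $\E rg\le\eta$. In both cases $\E r\chi\ge\E rg-2\eta$. For $h^+=(1-s)h+s\chi$, Taylor's formula and convexity give
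$$\mathcal L(h^+)\le\mathcal L(h)-s\,\E r(\chi-h)+2s^2B'^2/\eta,\qquad \E r(g-h)\ge\mathcal L(h)-\mathcal L(g).$$
Therefore
$$\mathcal L(h^+)-\mathcal L(g)\le(1-s)(\mathcal L(h)-\mathcal L(g))+3s\eta .$$
The choice $g=0$ shows that $h^+$ satisfies our two assumptions. After $N'=\lceil s^{-1}\log(2/\eta)\rceil$ steps we have $\mathcal L(h)\le\mathcal L(g)+4\eta$, which gives the claim for both values of $p$. Each step fails with probability at most $1/(20N')$ if we merge $C\log N'$ independent lists and use $d^CN$ samples for the estimates.
\end{proof}

\section{One Direction Seen Through a Gaussian Window}\label{sec:win}
\subsection{Windows and their tensors}
We recall some standard facts, see \cite[Section 5]{LV07}. Linear images of log-concave measures are log-concave. A real log-concave variable $X$ with mean $a$ and standard deviation $s$ has density at most $1/s$ and a log-concave tail function, and
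\begin{equation}\label{tails}
\PP(X\ge a)\ge1/e,\qquad \PP(|X-a|>ts)\le e^{1-t},\qquad\|X-a\|_p\le3ps\quad(p\ge1).
\end{equation}
By \cite{BoL}, \eqref{kls} implies $\E e^{(\phi-\E\phi)/\psi}\le3$ for $1$-Lipschitz $\phi$. Jensen's inequality and Kantorovich duality then give
\begin{equation}\label{W1}
\mathcal W_1(\mu_{\mathcal A},\mu)\le\psi\log(3/\mu(\mathcal A)).
\end{equation}

Fix $\sigma>0$, draw $x\sim\mu$, and draw $y$ from the Gaussian law $N_x=N(x,\sigma^2I_d)$. The conditional law of $x$ given $y$,
$$d\mu_y(x)\propto e^{-|x-y|^2/(2\sigma^2)}d\mu(x),$$
is called a \emph{random window of width $\sigma$}. These are the measures of Eldan's stochastic localization \cite{El}. We write $\E_y,\Var_y,\Cov_y$ for moments given $y$. In a window, $u=x/\sigma$ satisfies the Poincar\'e inequality with constant one, by the Brascamp--Lieb inequality \cite{BrL}. So do all its exponential tilts, whence
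\begin{equation}\label{subg}
\Cov_y(u)\preceq I_d,\qquad\E_ye^{\theta\cdot(u-\E_yu)}\le e^{|\theta|^2/2}\quad(\theta\in\R^d).
\end{equation}
The ratio $\mu_y(\mathcal A)/\mu(\mathcal A)$ is the density of $\int N_x\,d\mu_{\mathcal A}$ with respect to $\int N_x\,d\mu$. Since the $L_1$ distance of $N_x$ and $N_{x'}$ is at most $|x-x'|/\sigma$, \eqref{W1} implies
\begin{equation}\label{wide}
\E\Big|\frac{\mu_y(\mathcal A)}{\mu(\mathcal A)}-1\Big|\le\frac\psi\sigma\log\frac3{\mu(\mathcal A)} .
\end{equation}

For a window and a random variable $\phi$, define symmetric tensors $T_t(\phi)$ by the Taylor expansion at $\theta=0$
\begin{equation}\label{tensors}
\frac{\E_y[\phi\,e^{\theta\cdot u}]}{\E_y e^{\theta\cdot u}}=\sum_{t\ge0}T_t(\phi)[\theta].
\end{equation}
Thus $t!\,T_t(\phi)$ is the joint cumulant of $\phi$ and $t$ copies of $u$.

The algorithms use the response only through
$$Z=\max\{-1,\min\{1,\eps^2Y/32\}\}.$$
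As $\E Y^2\le1$, we have
\begin{equation}\label{clip}
|\widehat Y(\omega)-32\eps^{-2}\widehat Z(\omega)|\le\eps^2/32\quad\text{for all }\omega .
\end{equation}
In particular, $|\widehat Z(\omega)|\ge\gamma:=\eps^3/64$ if $\omega$ is $\eps$-heavy. For a guess $\bar\omega\in\R^d$ put $Z_{\bar\omega}=Ze_{-\bar\omega}(x)$. With a large absolute constant $C_1$, let
$$\rho=\lceil C_1\ell^4\rceil,\qquad H=128\rho,\qquad K=\lceil\psi\rceil H^3,\qquad R=16K^3 .$$
All these numbers are at most $\ell^C$. Let $\mathcal S$ be the set of powers of two in $[1/L,4\psi H^2]$. A unit vector $v$ is called \emph{light} if both $\PP(v\cdot x\ge H)$ and $\PP(v\cdot x\le-H)$ are at most $e^{-H^2/16}$.

The next proposition underlies both algorithms. It says that one of the tensors is large in the direction of the error of our guess.

\begin{prop}\label{prop:see}
Let $\omega$ be $\eps$-heavy, $\xi=\omega-\bar\omega$, $0<|\xi|\le L$ and $v=\xi/|\xi|$. Suppose that $|\xi|>\rho$ or that $v$ is not light. Then there is $\sigma\in\mathcal S$ such that, with probability at least $\gamma/4$, a random window of width $\sigma$ has one of the following properties.
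\begin{itemize}
\item[(a)] $|T_t(Z_{\bar\omega})[v]|\ge2R^{-t}$ for some $1\le t\le R$.
\item[(b)] For each integer $q\ge3$ there is $t$ with $q\le t+1\le1152R^4q$ and $|T_t(v\cdot u)[v]|\ge R^{-t-1}/4$.
\end{itemize}
\end{prop}

\subsection{The Analysis}
The tensors have norms that do not depend on the dimension. This induction is due to Li and Liu \cite{LL}. Related tensors appear in \cite{DKM,BKL}.

\begin{lemma}\label{lem:frob}
For $t\ge1$ we have $\|T_t(\phi)\|_F^2\le\E_y|\phi-\E_y\phi|^2$.
\end{lemma}
\begin{proof}
It suffices to treat real $\phi$. Write $e^{\theta\cdot u}/\E_ye^{\theta\cdot u}=\sum_tA_t(u)[\theta]$ with symmetric $A_t(u)$. Then $A_0=1$, $\E_yA_t=0$ for $t\ge1$, and $\partial_{u_i}A_t[\theta]=\theta_iA_{t-1}[\theta]$. For a symmetric tensor $S$ with slices $S_1,\dots,S_d$, the Poincar\'e inequality gives
$$\E_y\langle S,A_t\rangle^2\le\sum_i\E_y\langle S_i,A_{t-1}\rangle^2\le\dots\le\|S\|_F^2 .$$
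Now apply the Cauchy--Schwarz inequality to $\langle S,T_t(\phi)\rangle=\E_y[(\phi-\E_y\phi)\langle S,A_t\rangle]$.
\end{proof}

A heavy coefficient may come entirely from a small fraction of the windows. We therefore need to know that almost no window is thin in a given direction.

\begin{lemma}\label{lem:thin}
Let $|v|=1$, $\sigma\le1$ and $0<\eta\le1/2$. With probability at least $1-\eta$,
$$\Var_y(v\cdot x)^{1/2}\ge\frac{c\,\sigma}{\psi\log^2(1/\eta)} .$$
\end{lemma}
\begin{proof}
Let $a(y)$ and $s(y)$ be the mean and the standard deviation of $v\cdot x$ in the window. Suppose that $\mathcal Y=\{y:s(y)\le s_0\}$ has probability greater than $\eta$. We bound $s_0$ from below. Put
$$\mathcal E_x=\{y:|v\cdot x-a(y)|>h\,s(y)\},\qquad\mathcal G=\{x:N_x(\mathcal E_x)\le\eta^2/100\}.$$
By \eqref{tails}, $\int N_x(\mathcal E_x)\,d\mu\le e^{1-h}$. Hence $\mu(\mathcal G^c)\le(\eta/32)^{10}$ for a suitable $h\le C\log(1/\eta)$. The set of $x\in\mathcal G$ with $N_x(\mathcal Y)\ge\eta/2$ has measure at least $\eta/4$. After replacing $v$ by $-v$ if necessary, its part $\mathcal A$ in $\{v\cdot x\le0\}$ has measure at least $\eta/8$. The set $\mathcal A'=\{v\cdot x\ge1/20\}$ has measure at least $1/e-\sqrt2/20\ge1/4$.

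By \eqref{W1}, $\mathcal W_1(\mu_{\mathcal A},\mu_{\mathcal A'})\le D:=2\psi\log(24/\eta)$. Condition an optimal coupling on the event that the distance is at most $2D$, which has probability at least $1/2$. The new marginals live on $\mathcal A$ and $\mathcal A'$, have densities at most $16/\eta$ with respect to $\mu$, and are at $\mathcal W_2$-distance at most $2D$. Let $(x_0,x_1)$ be their $\mathcal W_2$-optimal coupling, and put
$$x'=(1-\vartheta)x_0+\vartheta x_1,\qquad\vartheta=\sigma/(4D).$$
Relative entropy with respect to a log-concave measure is convex along this interpolation \cite{Mc}. So the law of $x'$ has relative entropy at most $\log(16/\eta)$, and
$$\PP(x'\notin\mathcal G)\le\frac{\log(16/\eta)+\log2}{\log(1/\mu(\mathcal G^c))}\le\frac1{10}.$$
Also $\PP(|x_0-x_1|>4D)\le1/4$. Thus there are points $x\in\mathcal A$ and $x'\in\mathcal G$ with $|x-x'|\le\sigma$ and $v\cdot(x'-x)\ge\vartheta/20$.

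Since $\int(dN_x/dN_{x'})^2dN_{x'}\le e$, we have $N_x(\mathcal E_{x'})\le\sqrt e\,\eta/10$. Hence $N_x(\mathcal E_x\cup\mathcal E_{x'})<\eta/2$, and some $y\in\mathcal Y$ lies outside both sets. For this $y$, both $v\cdot x$ and $v\cdot x'$ are within $hs_0$ of $a(y)$. It follows that $s_0\ge\sigma/(160Dh)$.
\end{proof}

The third lemma is a dichotomy: either a variable is very close to Gaussian, or one of its cumulants of moderate order is large. Part (i) is a simple instance of the link between zero-free regions and normality \cite{MS}. Part (ii) is a power sum estimate of Tur\'an type, as in \cite{LMO}.

\begin{lemma}\label{lem:zero}
Let $U$ be a centered real variable with variance $s^2$, and suppose that $F(\lambda)=\E e^{\lambda U}\le e^{\lambda^2/2}$ for real $\lambda$.

(i) If $F$ has no zero in the disc $|\lambda|\le R$, then $|\log F(\lambda)-s^2\lambda^2/2|\le1$ for $|\lambda|\le2K$.

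(ii) Otherwise, for each integer $q\ge3$ there is $t$ with $q\le t+1\le1152R^4q$ such that the coefficient of $\lambda^t$ in $F'/F$ has modulus at least $R^{-t-1}/4$.
\end{lemma}
\begin{proof}
The function $F$ is entire, $F(0)=1$ and $|F(\lambda)|\le e^{|\lambda|^2/2}$.

(i) By the Borel--Carath\'eodory inequality, the coefficient of $\lambda^t$ in $\log F$ has modulus at most $R^{2-t}$. Moreover $\sum_{t\ge3}R^{2-t}(2K)^t\le16K^3/R=1$.

(ii) List the zeros $\zeta_1,\zeta_2,\dots$ with multiplicity and by increasing modulus. By Hadamard's factorization theorem, the coefficient in question is $-\sum_n\zeta_n^{-t-1}$ for $t\ge2$. By Jensen's formula there are at most $4r^2$ zeros in $|\lambda|\le r$. With $w_n=(\zeta_1/\zeta_n)^q$ this gives
$$\sum_n|w_n|\le|\zeta_1|^3\int_{|\zeta_1|}^\infty 12r^{-2}dr\le A:=12R^2 .$$
Put $p_j=\sum_nw_n^j$ and $\varrho=2A/(2A+1)$. Since $w_1=1$ and $\operatorname{Re}\frac w{1-w}\ge-|w|$ for $|w|<1$,
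$$\sum_{j\ge1}\varrho^j\operatorname{Re}p_j=\sum_n\operatorname{Re}\frac{\varrho w_n}{1-\varrho w_n}\ge2A-A=A .$$
If $|p_j|\le1/4$ for all $j\le8A^2$, the left side is at most $A/2+2A^2\varrho^{8A^2}$. This is less than $A$, because $\varrho^{-8A^2}\ge1+4A$. So $|p_j|>1/4$ for some $j\le1152R^4$, and we take $t=qj-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:see}]
We apply Lemma \ref{lem:zero} to $U=v\cdot(u-\E_yu)$ in the window. For $t\ge1$, the coefficient of $\lambda^t$ in $F'/F$ is $T_t(v\cdot u)[v]$. So (b) holds whenever $F$ has a zero in $|\lambda|\le R$.

Suppose first that $|\xi|>\rho$. Choose $\sigma\in\mathcal S$ with $\rho\le\lambda_0:=\sigma|\xi|<2\rho$. Then $\sigma\le1$. Since $|Z|\le1$, we have $|\E_yZe_{-\omega}|\ge\gamma/2$ with probability at least $\gamma/2$. By Lemma \ref{lem:thin}, $s\ge c\ell^{-3}$ outside an event of probability $\gamma/4$. Take a window with both properties, and assume that $F$ has no zero in $|\lambda|\le R$. If $C_1$ is large, then $|F(-\ii\lambda_0)|\le e^{1-s^2\lambda_0^2/2}\le\gamma/8$. Hence the function
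$$\Phi(\lambda)=\frac{\E_y[Z_{\bar\omega}e^{\lambda U}]}{F(\lambda)}=\sum_tT_t(Z_{\bar\omega})[v]\,\lambda^t$$
satisfies $|\Phi(-\ii\lambda_0)|\ge4$. On $|\lambda|\le2K$ it is analytic and bounded by $e^{5K^2}$. As $\lambda_0\le K$, Cauchy's estimates show that the terms with $t>8K^2$ contribute at most $e^{5K^2}2^{-8K^2}\le1$ at $-\ii\lambda_0$. The constant term contributes at most $1$. So $|T_t(Z_{\bar\omega})[v]|K^t\ge2\cdot2^{-t}$ for some $1\le t\le8K^2$, and (a) holds.

Suppose now that $v$ is not light, say $\mathcal A=\{v\cdot x\ge H\}$ has measure greater than $e^{-H^2/16}$. The other sign is symmetric. Choose $\sigma\in\mathcal S$ with $\sigma\ge2\psi H^2$. By \eqref{wide}, $\mu_y(\mathcal A)\ge\mu(\mathcal A)/2$ with probability at least $0.9$. Also $\E_y(v\cdot x)^2\le4$ with probability at least $3/4$. Take a window with both properties. If $F$ had no zero in $|\lambda|\le R$, then Lemma \ref{lem:zero}(i) at $\lambda=\sigma H/4\le K$ would give
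$$\mu_y(\mathcal A)\le\exp\big(-H(H-2)/4+H^2/8+1\big)<\tfrac12e^{-H^2/16},$$
a contradiction. So (b) holds.
\end{proof}

\section{The Case of Moderate Dimension}\label{sec:mod}
\subsection{The Algorithm}
Proposition \ref{prop:see} provides a tensor of bounded norm that is large at $v$. We do not try to maximize this tensor over the sphere. A short list containing one vector weakly correlated with $v$ is enough, since a small step along that vector improves the guess. Put
$$M=8R^2,\qquad\beta=1/(4M^2).$$
For a real tensor $T$ we define a set $\mathcal D(T)$ of unit vectors by recursion on the order. It is empty if $T$ vanishes or has order zero. Otherwise, view $T$ as a matrix with $d$ rows and take its singular value decomposition $T=\sum_as_a\,w_a\otimes S_a$, where the vectors $w_a$ and the tensors $S_a$ are orthonormal. Then $\mathcal D(T)$ consists of the vectors $\pm w_a$ and of the elements of all sets $\mathcal D(\sum_a\epsilon_aS_a)$, where $\epsilon_a\in\{0,\pm1\}$ and at most $4M^2$ of the $\epsilon_a$ are nonzero. For order $t$, this set is computed in $(2d)^{CM^2t}$ operations.

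Given $m_{\mathcal X}$ independent points of a window and their responses, let $\hat T_t(\phi)$ be defined by \eqref{tensors} with empirical means in place of $\E_y$. It is computed by dividing power series. With $C$ large enough, set
\begin{gather*}
q=3+\lceil\log_2d\rceil,\qquad t_1=1152R^4q,\qquad J=\lceil4\beta^{-2}\log(2L/\eps)\rceil,\\
m_{\mathcal Y}=\lceil8\gamma^{-1}\log(2J)\rceil,\qquad m_{\mathcal X}=(CdR^2)^{2t_1},\qquad\delta_0=\eps\,(CdH^3)^{-H^2}.
\end{gather*}

\algo{1}{
\item Set $\Xi_0=\{0\}$, and repeat the next three steps for $j=1,\dots,J$.
\item For each $\sigma\in\mathcal S$ draw $m_{\mathcal Y}$ new windows of width $\sigma$. Draw $m_{\mathcal X}$ points from each window and query them.
\item For each of these windows, each $\bar\omega\in\Xi_{j-1}$, each $1\le t\le t_1$ and each $\phi\in\{\operatorname{Re}Z_{\bar\omega},\operatorname{Im}Z_{\bar\omega},u_1,\dots,u_d\}$, compute $\mathcal D(\hat T_t(\phi))$.
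\item Form $\Xi_j$ by adding to $\Xi_{j-1}$ all points $\bar\omega+hw$, where $w$ lies in one of the sets computed for $\bar\omega$ and $h$ is a power of two in $[\beta\eps/4,L]$.
\item Return $\Xi=\{\bar\omega+\delta_0\alpha:\ \bar\omega\in\Xi_J,\ \alpha\in\mathbb N_0^d,\ \sum_i\alpha_i<H^2\}$.
}

\begin{theorem}\label{thm:list}
The cost of Algorithm 1 is at most $N=\exp((\ell+\log d)^C)$. For each $\eps$-heavy $\omega$ the following holds with probability at least $1/2$. The list $\Xi$ has a point within distance $\rho$ of $\omega$, and there are coefficients with
$$\Big\|e_\omega-\sum_{\omega'\in\Xi}a_{\omega'}e_{\omega'}\Big\|_2\le\frac\eps2,\qquad\sum_{\omega'\in\Xi}|a_{\omega'}|\le N .$$
In particular, $|\widehat Y(\omega')|\ge\eps/(2N)$ for some $\omega'\in\Xi$.
\end{theorem}

\subsection{The Analysis}
The point of the first lemma is that the correlation $\beta$ does not deteriorate with the order of the tensor. Its proof is loosely related to the reweighting arguments of \cite{BKS}.

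\begin{lemma}\label{lem:list}
If $T$ has order $t$, $|v|=1$ and $|T[v]|>M^{-t}\|T\|_F$, then $v\cdot w\ge\beta$ for some $w\in\mathcal D(T)$.
\end{lemma}
\begin{proof}
We use induction on $t$. For $t=0$ the hypothesis cannot hold. Let $t\ge1$ and $\|T\|_F=1$. Put $\theta=|T[v]|$ and $I=\{a:|S_a[v]|>\theta/2\}$.

If $|I|\ge4M^2$, a signed sum $S$ of $4M^2$ of the $S_a$ has $\|S\|_F=2M$ and $S[v]\ge2M^2\theta$. If $|S_a[v]|\ge M\theta$ for some $a$, take $S=S_a$. In either case $|S[v]|/\|S\|_F\ge M\theta>M^{-(t-1)}$, and the induction hypothesis applies to $S$.

In the remaining case we use $T[v]=\sum_as_a(v\cdot w_a)S_a[v]$, where $\sum_as_a^2=1$ and $\sum_a(v\cdot w_a)^2\le1$. The indices outside $I$ contribute at most $\theta/2$. Hence
$$\frac\theta2\le M\theta\,\max_a|v\cdot w_a|\sum_{a\in I}s_a\le2M^2\theta\,\max_a|v\cdot w_a| .\qedhere$$
\end{proof}

\begin{lemma}\label{lem:est}
Fix a window and one of the variables $\phi$ in Algorithm 1. With probability at least $1/2$, we have $\|\hat T_t(\phi)-T_t(\phi)\|_F\le\frac12(2R^2)^{-t}$ for all $1\le t\le t_1$.
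\end{lemma}
\begin{proof}
Adding constants to $u$ or $\phi$ changes neither tensor. So we may assume that both are centered, and then $\|\phi\|_4\le12$. For a multi-index $\alpha$ of degree $t$, \eqref{tails} gives $\|u^\alpha\|_4\le(12t)^t$. Power series form a Banach algebra under the norm $\|\sum a_\alpha\theta^\alpha\|=\sum|a_\alpha|r^{\deg\alpha}$, where we take $r=1/(200d)$. We have
$$\sum_{\alpha\ne0}\frac{r^{\deg\alpha}}{\alpha!}\|u^\alpha\|_4\le\sum_{t\ge1}(12erd)^t\le\frac14 .$$
So the denominator of \eqref{tensors} is within $1/4$ of $1$, and the numerator has norm at most $C$. The same sum, applied to the standard deviations of the coefficients, shows that both empirical series have expected error at most $Cm_{\mathcal X}^{-1/2}$. By Markov's inequality and the Neumann series, the quotients differ by at most $Cm_{\mathcal X}^{-1/2}$ with probability $1/2$. The norm $\|T\|_F$ of a symmetric tensor is at most the sum of the moduli of the coefficients of $T[\theta]$. Hence the error in order $t$ is at most $C(200d)^tm_{\mathcal X}^{-1/2}$.
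\end{proof}

For variables with exponential tails, polynomial approximation of $e^{\ii\lambda X}$ can require a degree exponential in $\lambda$. This is why we keep improving the guess until its error points in a light direction.

\begin{lemma}\label{lem:taylor}
Suppose that $|\xi|\le\eps/2$, or that $|\xi|\le\rho$ and $\xi/|\xi|$ is light. Then $e_\xi$ is within $\eps/2$ in $L_2(\mu)$ of a combination of the $e_{\delta_0\alpha}$ with $\alpha\in\mathbb N_0^d$ and $\sum\alpha_i<H^2$. The moduli of the coefficients sum to at most $\exp((\ell+\log d)^C)$.
\end{lemma}
\begin{proof}
In the first case the constant $1$ will do. In the second, let $X=\xi\cdot x/|\xi|$ and $n=H^2$. Both tails of $X$ are log-concave, at least $1/e$ at $0$, and at most $e^{-H^2/16}$ at $H$. So $\PP(|X|\ge t)\le2e^{-tH/32}$ for $t\ge H$. Integration gives $\E X^{2n}\le H^{2n}+2(2n)!(32/H)^{2n}$. Thus the Taylor polynomial $P(z)=\sum_{j<n}z^j/j!$ satisfies
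$$\|e_\xi-P(\ii\xi\cdot x)\|_2\le\frac{\rho^n\|X^n\|_2}{n!}\le\Big(\frac{e\rho H}n\Big)^n+2\Big(\frac{64\rho}H\Big)^n\le3\cdot2^{-n}\le\frac\eps4 .$$
Now replace $\ii\xi\cdot x$ by $z(x)=\sum_j\xi_j(e^{\ii\delta_0x_j}-1)/\delta_0$. Both have modulus at most $\rho|x|$, and they differ by at most $\rho\delta_0|x|^2/2$. So $P$ changes by at most $\delta_0n(1+\rho|x|)^n$. By \eqref{tails} and the choice of $\delta_0$, this has $L_2$ norm at most $\eps/4$. Finally, $P(z(x))$ is a combination of the required form, with coefficient sum at most $n(2\rho\sqrt d/\delta_0)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
One round multiplies the size of the list by at most $\exp((\ell+\log d)^C)$, and $J\le\ell^C$. This gives the cost.

We follow one guess $\bar\omega\in\Xi_j$ through the rounds, starting from $0$, and stop when $\xi=\omega-\bar\omega$ satisfies the hypothesis of Lemma \ref{lem:taylor}. Until then Proposition \ref{prop:see} applies. In case (a), the real or the imaginary part $\phi$ of $Z_{\bar\omega}$ has $|T_t(\phi)[v]|\ge R^{-t}$. In case (b) we have $T_t(v\cdot u)=\sum_iv_iT_t(u_i)$, so some $\phi=u_i$ has $|T_t(\phi)[v]|\ge R^{-t-1}/(4\sqrt d)$. Here $2^t\ge4d$ by the choice of $q$. In both cases, by Lemma \ref{lem:frob},
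$$|T_t(\phi)[v]|\ge(2R^2)^{-t},\qquad\|T_t(\phi)\|_F\le1,\qquad1\le t\le t_1 .$$
On the event of Lemma \ref{lem:est}, it follows that $|\hat T_t(\phi)[v]|>M^{-t}\|\hat T_t(\phi)\|_F$. Lemma \ref{lem:list} then provides $w$ with $v\cdot w\ge\beta$. For the power of two $h\in(\beta|\xi|/2,\beta|\xi|]$,
$$|\xi-hw|^2\le|\xi|^2-2h\beta|\xi|+h^2\le(1-\beta^2/2)|\xi|^2 ,$$
and $\bar\omega+hw$ becomes our next guess.

The windows of a round are independent of the current guess. Each window of the right width succeeds with probability at least $\gamma/8$, so a round fails with probability at most $1/(2J)$. If no round fails, we stop within $J$ rounds, because $(1-\beta^2/2)^{J/2}L\le\eps/2$. Multiplying the approximation of Lemma \ref{lem:taylor} by $e_{\bar\omega}$ gives the required combination. The last assertion follows from $\|Y\|_2\le1$.
\end{proof}

\subsection{Discussion on tractability}
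No list of polynomial size has the covering property of Theorem \ref{thm:list}. Take $Y=1$ on the cube $[-\sqrt3,\sqrt3]^d$, with $L=1/\eps=d$ large, and choose $b\in[2\rho,4\rho]$ with $|\sin(\sqrt3b)|=1$. The vectors with $s=\lfloor\log d/\log(7\rho)\rfloor$ entries equal to $b$, and all others zero, are $\eps$-heavy. They are more than $2\rho$ apart, and there are at least $d^{c\log d/\log\log d}$ of them.

Such frequencies come from the shape of the body and tell us nothing new about $Y$. To obtain a cost polynomial in $d$, we must discard them without listing them.

\section{The General Case}\label{sec:gen}
\subsection{The Algorithm}
For the Gaussian measure one can restrict attention to the leading eigenspace of a smoothed version of $H^f$ \cite{DKKTZ}. For other measures, $f$ can be correlated with a direction on which it does not depend, because $\mu$ couples that direction to the relevant ones. We therefore add the directions coupled to those already found, and repeat. This process need not stabilize. We shall show that it can nevertheless be stopped after $\ell^C$ steps. Set
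\begin{gather*}
t_0=3456R^4,\qquad J_0=\lceil2R^8\ell\rceil,\qquad n_0=(J_0+1)(2t_0J_0+1),\qquad n_1=\lceil\log_2(2/\eps)\rceil,\\
n=n_1(n_0+144n_1^2\rho^2+1),\qquad\tau=\exp(-\ell^{C_2}),\qquad\delta=\tau^8,
\end{gather*}
where the absolute constant $C_2$ is chosen last. Note that $n\le\ell^C$.

Let $(y_r)_{r\ge0}$ be a standard Brownian motion started at $x\sim\mu$, with increments independent of $(x,Y)$. Then $y_r$ defines a window of width $\sqrt r$. Put $r_0=\tau^2$, $r_1=\tau^{-2}$ and
$$\Gamma_r(y)=\frac1r\Cov(x\mid y_r=y),\qquad f_0(y)=\E[Z\mid y_{r_0}=y],\qquad b(y)=\frac1\tau\Cov(Z,x\mid y_{r_0}=y).$$
Differentiation gives $b=\tau\nabla f_0$. By \eqref{subg}, $0\preceq\Gamma_r\preceq I_d$ and $|b|\le1$.

The coupling between directions is measured by a random triple $(W,z,z')$, defined as follows. Draw $r$ uniformly from $[r_0,r_1]$, and draw $y_r$. Given these, draw the path $(y_s)_{s\le r}$, and draw independently the points $s_1>\dots>s_\nu$ of a Poisson process on $[r_0,r]$ with intensity $ds/s$. Set
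$$z=y_{r_0},\qquad\Pi=\Gamma_{s_1}(y_{s_1})\cdots\Gamma_{s_\nu}(y_{s_\nu}),$$
where an empty product is $I_d$. Let $(z',\Pi')$ be an independent copy given $(r,y_r)$, and put $W=\Pi'^T\Pi$. The operator norm of $W$ is at most one.

\algo{2}{
\item Set $V_0=\{0\}$, and repeat the next two steps for $j=0,\dots,n-1$.
\item Let $P_j$ be the orthogonal projection onto $V_j$. Compute a symmetric Monte Carlo estimate $\hat\Sigma_j$, accurate to $\delta$ in operator norm, of
$$\Sigma_j=\E\big[W\big(P_j+b(z)b(z)^T\big)W^T\big].$$
\item Let $V_{j+1}$ be spanned by $V_j$ and the eigenvectors of $\hat\Sigma_j$ with eigenvalue greater than $2\delta$.
\item Return $V_n$.
}

\begin{theorem}\label{thm:reduce}
With probability at least $1/2$, Algorithm 2 has cost at most $d^Ce^{\ell^C}$ and returns a subspace with $\dim V_n\le e^{\ell^C}$ and the following property. If there is an $\eps$-heavy frequency, then there is an $\eps^2/32$-heavy frequency in $V_n$.
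\end{theorem}

\subsection{The Analysis}
We first explain how $\hat\Sigma_j$ is computed. Given $y_r$, the path is obtained by drawing $x$ from the window and joining it to $y_r$ by a Brownian bridge. Only finitely many times are needed. Each $\Gamma_s(y_s)$, and also $b(z)$, is a covariance in a window. From $N$ samples we estimate it with expected error $Cd/\sqrt N$, and we project the estimate onto $\{0\preceq\Gamma\preceq I_d\}$ or onto the unit ball. The expected number of factors in $W$ is at most $8\log(1/\tau)$. Averaging $N$ such experiments gives $\Sigma_j$ with expected error $Cd\log(1/\tau)/\sqrt N$.

With $N=(dn/\delta)^C$, Markov's inequality shows that, with probability at least $1/2$, all estimates are accurate and the cost is as stated. We assume this from now on. Since $\operatorname{tr}\Sigma_j\le\dim V_j+1$, Weyl's inequality gives
$$\dim V_n\le(1+1/\delta)^n\le e^{\ell^C}.$$
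Moreover,
\begin{equation}\label{small}
\E|P_jW^Tw|^2+\E(w^TWb(z))^2=w^T\Sigma_jw\le3\delta|w|^2\qquad\text{for }w\perp V_{j+1}.
\end{equation}

\subsubsection{Approximate independence of separated layers}
The matrix $W$ controls covariances in all windows at once. The underlying derivative of the reversed diffusion is familiar from the Brownian transport map \cite{MiS}.

\begin{lemma}\label{lem:cov}
Let $\phi,\chi$ be $C^1$ functions which, together with their gradients, are square integrable for the law of $y_{r_0}$. For every $r'\in[r_0,r_1]$,
$$\E\big|\Cov(\phi(y_{r_0}),\chi(y_{r_0})\mid y_{r'})\big|\le r_1\,\E\big|\nabla\chi(z')^TW\nabla\phi(z)\big| .$$
\end{lemma}
\begin{proof}
Both $z$ and $z'$ have the law of $y_{r_0}$, which has a smooth positive density. By approximation we may thus assume $\phi,\chi\in C_c^\infty$. As $r$ decreases, $y_r$ is a diffusion with unit diffusion matrix and drift $(\E[x\mid y_r]-y_r)/r$ \cite{HP}. The Jacobian of the drift is $(\Gamma_r-I_d)/r$, which is bounded for $r\ge r_0$. The derivative of $y_{r_0}$ with respect to the starting point $y_r$ solves the linearized equation along the path. It therefore equals
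$$\frac{r_0}r\sum_{\nu\ge0}\int_{r>s_1>\dots>s_\nu>r_0}\Gamma_{s_\nu}(y_{s_\nu})\cdots\Gamma_{s_1}(y_{s_1})\,\frac{ds_1}{s_1}\cdots\frac{ds_\nu}{s_\nu},$$
which is the expectation of $\Pi^T$ given the path. So the function $\phi_r(y)=\E[\phi(y_{r_0})\mid y_r=y]$ satisfies $\nabla\phi_r(y_r)=\E[\Pi\nabla\phi(z)\mid r,y_r]$. Likewise $\nabla\chi_r(y_r)=\E[\Pi'\nabla\chi(z')\mid r,y_r]$.

As $r$ decreases, $\phi_r(y_r)$ and $\chi_r(y_r)$ are martingales. By It\^o's formula, the conditional covariance equals
$$\int_{r_0}^{r'}\E[\nabla\phi_r(y_r)\cdot\nabla\chi_r(y_r)\mid y_{r'}]\,dr .$$
We insert the two gradient formulas, use the conditional independence of the two copies, and take absolute values.
\end{proof}

Fix an $\eps$-heavy $\omega$. Put $V_{n+1}=\R^d$, and decompose $\omega$ into \emph{layers},
$$\omega=\omega_1+\dots+\omega_{n+1},\qquad\omega_i\in V_i\cap V_{i-1}^\perp,\qquad X_i=\omega_i\cdot x .$$
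We give the variable $Z$ the index $0$. A \emph{monomial} is a variable of the form
$$Z^a\prod_{i=1}^{n+1}e^{-\ii\lambda_iX_i}X_i^{\alpha_i},\qquad a,\lambda_i\in\{0,1\},\quad\alpha_i\in\mathbb N_0,\quad\sum_i\alpha_i\le t_0 .$$
Two monomials $\phi,\chi$ are \emph{separated} if, for some integer $j\ge1$, $\phi$ involves only indices less than $j$ and $\chi$ only indices greater than $j$.

Below, $Q$ denotes quantities bounded by $e^{\ell^C}$, with $C$ independent of $C_2$. Thus $Q\tau$ is as small as we need once $C_2$ is large. There are at most $Q$ monomials. By \eqref{tails}, they and their derivatives in the $X_i$ have $L_4$ norms at most $Q$. This remains true when $x$ is replaced by $(1-\vartheta)x+\vartheta y_{r_0}$ with $0\le\vartheta\le1$.

\begin{lemma}\label{lem:sep}
Let $\phi,\chi$ be separated monomials. For windows of any width $\sigma\in[\tau,1/\tau]$ we have $\E|\Cov_y(\phi,\chi)|\le Q\tau$. If all exponents $\alpha_i$ vanish, then also $|\Cov(\phi,\chi)|\le Q\tau$.
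\end{lemma}
\begin{proof}
We may assume $j\le n$, since otherwise $\chi=1$. Write $\phi=Z^ap(x)$ and $y=y_{\sigma^2}$. Replacing $x$ by $y_{r_0}$ moves each $X_i$ by a Gaussian of standard deviation at most $L\tau$. So it changes $p$ and $\chi$ by at most $Q\tau$ in $L_2$. After this, the Markov property allows us to replace $Z$ by $f_0(y_{r_0})$.

We apply Lemma \ref{lem:cov} to $f_0^ap$ and $\chi$. Here $\nabla p=P_{j-1}\nabla p$, $\nabla f_0=b/\tau$ and $\nabla\chi=\sum_{i>j}\chi_i\omega_i$, where $\chi_i=\partial\chi/\partial X_i$. The resulting bound is at most
$$\tau^{-2}\sum_{i>j}\E\Big[|\chi_i(z')|\Big(\tau^{-1}|p(z)|\,|\omega_i^TWb(z)|+|\nabla p(z)|\,|P_{j-1}W^T\omega_i|\Big)\Big].$$
Since $\omega_i\perp V_j$, H\"older's inequality and \eqref{small} bound this by $Q\tau^{-3}\sqrt\delta=Q\tau$.

If the $\alpha_i$ vanish, then $|\phi|,|\chi|\le1$. Take $\sigma=1/\tau$ and apply \eqref{wide} to the level sets of the real and imaginary parts of $\chi$. This gives $\E|\E_y\chi-\E\chi|\le C\psi\tau$. The second claim follows from the law of total covariance.
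\end{proof}

\subsubsection{A heavy frequency occupies few layers}
\begin{lemma}\label{lem:sparse}
There is a set $S$ of at most $n_0$ indices such that $\sum_{i\notin S}|\omega_i|^2\le\rho^2$.
\end{lemma}
\begin{proof}
Start from $S=\{0\}$. Suppose that $\xi=\sum_{i\notin S}\omega_i$ has norm greater than $\rho$, and put $\bar\omega=\omega-\xi$ and $v=\xi/|\xi|$. Let $v_i$ denote the layers of $v$, and let $v_I=\sum_{i\in I}v_i$. Take the width $\sigma$ from Proposition \ref{prop:see}. By Lemma \ref{lem:sep} and Markov's inequality, outside an event of probability $\gamma/8$ we have
\begin{equation}\label{goodwin}
|\E_y\phi|\le Q\ \text{ for all monomials},\qquad|\Cov_y(\phi,\chi)|\le Q\tau\ \text{ for all separated pairs}.
\end{equation}
So we can fix a window that satisfies \eqref{goodwin} and one of the properties (a), (b).

A joint cumulant of at most $t_0$ variables is a polynomial in their mixed moments, of degree at most $t_0$ and with coefficient sum at most $Q$. It vanishes when the variables split into two nonempty groups across which all mixed moments factor. If the moments are bounded by $Q$ and factor up to $Q\tau$, its modulus is therefore at most $Q\tau$.

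\emph{Case (a).} Expand $T_t(Z_{\bar\omega})[v]$ by multilinearity into at most $Q$ joint cumulants of $Z_{\bar\omega},v_{i_1}\cdot u,\dots,v_{i_t}\cdot u$. Their mixed moments are means of monomials, times factors at most $Q$. The variable $Z_{\bar\omega}$ involves only indices in $S$.

Suppose that one index, say $i_1$, has distance greater than $t$ from $S$. Then there are integers $j\in[i_1-t,i_1)$ and $j'\in(i_1,i_1+t]$ that are not among $i_1,\dots,i_t$, and $[j,j']$ misses $S$. Each product of our variables splits as $\phi_1\phi_2\phi_3$, with indices below $j$, between $j$ and $j'$, and above $j'$. By \eqref{goodwin}, up to errors $Q\tau$,
$$\E_y[\phi_1\phi_2\phi_3]\approx\E_y\phi_1\,\E_y\phi_2\,\E_y\phi_3\approx\E_y\phi_2\,\E_y[\phi_1\phi_3].$$
So this cumulant is at most $Q\tau$. Let $I$ be the $t$-neighborhood of $S$. The remaining terms sum to $T_t(Z_{\bar\omega})[v_I]$, and Lemma \ref{lem:frob} gives $|v_I|^t\ge2R^{-t}-Q\tau\ge R^{-t}$. Thus $|v_I|\ge1/R$.

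\emph{Case (b).} Take $q=3$, so that $2\le t<t_0$. Expand $T_t(v\cdot u)[v]$ into joint cumulants of $v_i\cdot u,v_{i_1}\cdot u,\dots,v_{i_t}\cdot u$. If one of the indices lies outside $I_i=[i-t,i+t]$, an unused integer separates it from $i$, and the cumulant is at most $Q\tau$. By Lemma \ref{lem:frob} and the Cauchy--Schwarz inequality,
$$\frac{R^{-t-1}}8\le\sum_i|v_i|\,|v_{I_i}|^t\le\sqrt{2t+1}\,\max_i|v_{I_i}|^{t-1}.$$
Since $t+1\le3(t-1)$ and $8\sqrt{2t+1}\le R^{t-1}$, some $i$ has $|v_{I_i}|\ge R^{-4}$.

In either case, we add at most one index to $S$ and then pass to the $t_0$-neighborhood. This multiplies $|\xi|^2$ by at most $1-R^{-8}$. As $|\xi|\le L$ at the start, we reach $|\xi|\le\rho$ within $J_0$ steps. At that time $S$ is covered by $J_0+1$ intervals with $2t_0J_0+1$ elements each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduce}]
By Lemma \ref{lem:sparse}, at most $n_0+144n_1^2\rho^2$ layers have $|\omega_i|>1/(12n_1)$. By the choice of $n$, some interval $I\subset\{1,\dots,n\}$ with $n_1$ elements contains none of them. H\"older's inequality and \eqref{tails} give
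$$\Big\|\prod_{i\in I}(e^{-\ii X_i}-1)\Big\|_2\le\prod_{i\in I}\|X_i\|_{2n_1}\le2^{-n_1}\le\frac\eps2 .$$
Multiply the product by $Y\prod_{i\notin I}e^{-\ii X_i}$, expand, and take expectations. With $\omega_{I'}=\sum_{i\in I'}\omega_i$ we obtain
$$\Big|\sum_{I'\subset I}(-1)^{|I'|}\,\widehat Y(\omega-\omega_{I'})\Big|\le\frac\eps2 .$$
The term $I'=\emptyset$ has modulus at least $\eps$. So some nonempty $I'$ has $|\widehat Y(\omega-\omega_{I'})|\ge2^{-n_1}\eps/2\ge\eps^2/8$.

Choose $j\in I'$, and write $\omega-\omega_{I'}=\omega'+\omega''$, where $\omega'$ collects the layers below $j$ and $\omega''$ those above $j$. Then $\omega'\in V_n$ and $|\omega'|\le L$. The monomials $Ze_{-\omega'}$ and $e_{-\omega''}$ are separated, so Lemma \ref{lem:sep} gives $|\widehat Z(\omega')|\ge|\widehat Z(\omega'+\omega'')|-Q\tau$. Using \eqref{clip} twice, we conclude that
$$|\widehat Y(\omega')|\ge\eps^2/8-\eps^2/16-Q\tau\ge\eps^2/32 .\qedhere$$
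\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Run Algorithm 2. If its cost or the dimension exceeds the stated bound, or if $V_n=\{0\}$, stop and return $\{0\}$. Otherwise let $P$ be the projection onto $V_n$. The law of $Px$ is log-concave and satisfies \eqref{kls} and \eqref{round} in $V_n$. We sample its windows, together with the responses, by drawing $x$ from the measure proportional to $e^{-|Px-y|^2/(2\sigma^2)}d\mu(x)$ and querying at $x$. For frequencies in $V_n$, the pair $(Px,Y)$ has the same Fourier coefficients as $(x,Y)$. Apply Theorem \ref{thm:list} to this pair, with threshold $\eps^2/32$. Since $\log\dim V_n\le\ell^C$, its bound $N$ is at most $e^{\ell^C}$.
\end{proof}

This completes the proofs of Theorems \ref{thm:barron} and \ref{thm:main}.

\subsection{Discussion on tractability}
The exponent of $d$ in \eqref{cost} does not depend on $k,m,\Lambda$ or $\eps$, and the number of cosines in $\hat f$ does not depend on $d$ at all. For fixed $k$, the total cost remains polynomial in $d$ as long as $m\Lambda/\eps\le\exp((\log d)^{c})$. It is quasi-polynomial when $m,\Lambda,1/\eps$ are polynomial in $d$ and $k$ is polylogarithmic. An exponential dependence on $k$ is unavoidable, since the class contains the Lipschitz functions of $k$ coordinates. Neither the diameter of the body nor the singular values of $H^f$ enter the bound, whereas both appear in the estimate of \cite[Section 5.2]{FSV}.

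\section{Extensions and Generalizations}\label{sec:ext}
\subsection{Noisy measurements}
Suppose that a query returns $Y=f(x)+e(x)+\zeta$, where $f\in\mathcal R(k,m,\Lambda)$, the function $e$ is an arbitrary systematic error, and $\zeta$ is random noise with conditional mean zero. Normalize so that $\E Y^2\le1$. For every $h$ we have $\E(Y-h)^2=\|f+e-h\|_2^2+\E\zeta^2$. Theorem \ref{thm:barron} and Lemma \ref{lem:ridge} therefore give
$$\|f-\hat f\|_2\le2\|e\|_2+\eps$$
at the cost \eqref{cost}. This covers the combination of deterministic and random errors discussed in \cite[Section 5.1]{FSV}.

\subsection{Classification}
Let $\mathcal H_k$ be the class of all $\{\pm1\}$-valued functions of the signs of $k$ affine forms. For $k=1$ these are the halfspaces and the constants.

\begin{corollary}
Let $\mu$ be any log-concave probability measure on $\R^d$, and let $Y\in\{\pm1\}$. At cost $d^C\exp((\psi+k\log(4/\eps))^C)$ one can compute a classifier $h$ such that, with probability at least $0.8$,
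$$\PP(h(x)\ne Y)\le\inf_{g\in\mathcal H_k}\PP(g(x)\ne Y)+\eps .$$
\end{corollary}
\begin{proof}
The class is affine invariant, so we may assume \eqref{round}. Given $g\in\mathcal H_k$, scale its affine forms to have unit gradients. Replace each sign by a linear ramp of width $c\eps/k$, and replace the Boolean function by its multilinear extension. The new function is bounded by one and belongs to $\mathcal R(k,1,Ck^2/\eps)$. It differs from $g$ on a set of measure at most $\eps/8$, because one-dimensional marginals have density at most $\sqrt2$.

Lemma \ref{lem:ridge} and Theorem \ref{thm:barron} with $p=1$ now give $\hat f$ with $\E|Y-\hat f|\le2\PP(g\ne Y)+\eps$ for all $g\in\mathcal H_k$. As in \cite{KKMS}, the error of $\operatorname{sign}(\hat f-\theta)$, averaged over $\theta\in[-1,1]$, is at most $\E|Y-\hat f|/2$. A threshold within $\eps/2$ of the best one is found from $C\eps^{-2}$ further samples.
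\end{proof}

\subsection{Open questions}
Our bound is quasi-polynomial in $1/\eps$. We do not know whether a polynomial bound holds for all convex bodies, even for $k=m=1$. The example in Section \ref{sec:mod} shows that an algorithm achieving it cannot proceed by locating all heavy frequencies as in Theorem \ref{thm:list}. We also use the geometry of the body in order to sample the windows. It is open whether queries to $f$, together with independent samples from an otherwise unknown log-concave measure, would suffice.

\begin{thebibliography}{99}\small
\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728, 2026.
\bibitem{BKS} B. Barak, J. Kelner, and D. Steurer, \emph{Dictionary learning and tensor decomposition via the sum-of-squares method}, STOC 2015.
\bibitem{Ba} A. R. Barron, \emph{Universal approximation bounds for superpositions of a sigmoidal function}, IEEE Trans. Inform. Theory \textbf{39} (1993), 930--945.
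\bibitem{BKL} P. Bizeul, B. Klartag, and J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474, 2026.
\bibitem{BoL} S. Bobkov and M. Ledoux, \emph{Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution}, Probab. Theory Related Fields \textbf{107} (1997), 383--400.
\bibitem{BrL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22} (1976), 366--389.
\bibitem{CKM} S. Chen, A. Klivans, and R. Meka, \emph{Efficiently learning one hidden layer ReLU networks from queries}, NeurIPS 2021.
\bibitem{CDDKP} A. Cohen, I. Daubechies, R. DeVore, G. Kerkyacharian, and D. Picard, \emph{Capturing ridge functions in high dimensions from point queries}, Constr. Approx. \textbf{35} (2012), 225--243.
\bibitem{DKKTZ} I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, and N. Zarifis, \emph{Agnostically learning multi-index models with queries}, FOCS 2024, arXiv:2312.16616.
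\bibitem{DKM} I. Diakonikolas, D. Kane, and M. Ma, \emph{Robust learning of multi-index models under logconcave distributions via weak partial learners}, arXiv:2610.41961, 2026.
\bibitem{DKR} I. Diakonikolas, D. Kane, and L. Ren, \emph{Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals}, ICML 2023.
\bibitem{DM} B. Doerr and S. Mayer, \emph{The recovery of ridge functions on the hypercube suffers from the curse of dimensionality}, J. Complexity \textbf{63} (2021).
\bibitem{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.
\bibitem{FSV} M. Fornasier, K. Schnass, and J. Vyb\'iral, \emph{Learning functions of few arbitrary linear parameters in high dimensions}, Found. Comput. Math. \textbf{12} (2012), 229--262.
\bibitem{FVD} M. Fornasier, J. Vyb\'iral, and I. Daubechies, \emph{Robust and resource efficient identification of shallow neural networks by fewest samples}, Inf. Inference \textbf{10} (2021), 625--695.
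\bibitem{GL} O. Goldreich and L. Levin, \emph{A hard-core predicate for all one-way functions}, STOC 1989.
\bibitem{GKK} P. Gopalan, A. Kalai, and A. Klivans, \emph{Agnostically learning decision trees}, STOC 2008.
\bibitem{HP} U. Haussmann and E. Pardoux, \emph{Time reversal of diffusions}, Ann. Probab. \textbf{14} (1986), 1188--1205.
\bibitem{Jo} L. K. Jones, \emph{A simple lemma on greedy approximation in Hilbert space and convergence rates for projection pursuit regression and neural network training}, Ann. Statist. \textbf{20} (1992), 608--613.
\bibitem{KKMS} A. Kalai, A. Klivans, Y. Mansour, and R. Servedio, \emph{Agnostically learning halfspaces}, SIAM J. Comput. \textbf{37} (2008), 1777--1805.
\bibitem{Kl} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023), Paper No. 4.
\bibitem{KM} E. Kushilevitz and Y. Mansour, \emph{Learning decision trees using the Fourier spectrum}, SIAM J. Comput. \textbf{22} (1993), 1331--1348.
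\bibitem{LMO} J. Lagarias, H. Montgomery, and A. Odlyzko, \emph{A bound for the least prime ideal in the Chebotarev density theorem}, Invent. Math. \textbf{54} (1979), 271--296.
\bibitem{LL} J. Li and A. Liu, \emph{Clustering mixtures with almost optimal separation in polynomial time}, STOC 2022, arXiv:2112.00706.
\bibitem{Liu} A. Liu, \emph{Provably extracting the features from a general superposition}, arXiv:2512.15987, 2025.
\bibitem{LV06} L. Lov\'asz and S. Vempala, \emph{Fast algorithms for logconcave functions: sampling, rounding, integration and optimization}, FOCS 2006.
\bibitem{LV07} L. Lov\'asz and S. Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms \textbf{30} (2007), 307--358.
\bibitem{MUV} S. Mayer, T. Ullrich, and J. Vyb\'iral, \emph{Entropy and sampling numbers of classes of ridge functions}, Constr. Approx. \textbf{42} (2015), 231--264.
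\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.
\bibitem{MS} M. Michelen and J. Sahasrabudhe, \emph{Central limit theorems and the geometry of polynomials}, arXiv:1908.09020, 2019.
\bibitem{MiS} D. Mikulincer and Y. Shenfeld, \emph{The Brownian transport map}, Probab. Theory Related Fields \textbf{190} (2024), 379--444.
\bibitem{TC} H. Tyagi and V. Cevher, \emph{Learning non-parametric basis independent models from point queries via low-rank methods}, Appl. Comput. Harmon. Anal. \textbf{37} (2014), 389--412.
\end{thebibliography}
\end{document}
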